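\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\half}{\tfrac12}
\newcommand{\lap}{\lessapprox}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bb}{\mathfrak b}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title{The sup norm of Hecke--Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $u$ be a Hecke--Maass cusp form for $\Gamma=PSL_2(\mz)$, with $\|u\|_2=1$ and Laplace eigenvalue $\frac14+T^2$.
\begin{mytheo}\label{thm}
For every compact set $K\subset\mh$,
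\begin{equation}
\max_{z\in K}|u(z)|\ll_K T^{\frac25-\frac1{20000}}.
\end{equation}
\end{mytheo}
The exponent in the literature is $5/12+\varepsilon$, due to Iwaniec and Sarnak \cite{IS}; see \cite{HK} \cite{HH} for recent accounts. Their amplification method would give $3/8+\varepsilon$ if one had a good lower bound for short sums of squares of Hecke eigenvalues \cite[Remark 1.6]{IS}. Young \cite{Young} supplied such a bound, and obtained the exponent $3/8$, for the Eisenstein series. Blomer \cite{Blomer} then reached $1/3$ in that case by van der Corput's method. For cusp forms the lower bound is unknown, and the proof below uses no amplifier.

We continue $u$ to a circle of complex points around $z$ and square it there. This isolates the part of the spectrum of $u^2$ near $2T$, and leads to a large sieve inequality weighted by central $L$-values. Weyl differencing and Poisson summation, applied to that inequality, stop at the exponent $2/5$. We pass it by finding cancellation in the dual sum. We do not reach $3/8$ unconditionally, although the method gives it under the Lindel\"of hypothesis for $L$-functions of degree two.

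Several ideas are borrowed. Sarnak \cite{Sarnak} and Bernstein and Reznikov \cite{BR} squared analytically continued eigenfunctions in order to bound triple products; we run their argument in the opposite direction. Watson's formula was combined with a first moment of $GL_3\times GL_2$ $L$-functions by Blomer, Khan and Young \cite{BKY}, and by Humphries and Khan \cite{HK}, in work on the $L^4$ norm. Fourth moments of another kind give sup norm bounds in the level aspect \cite{KNS}.

\section{Notation and summary of the argument}
We take $u$ real and $T$ large. The notation $A\lap B$ means $|A|\ll T^\varepsilon B$, and a quantity is \emph{negligible} if it is $O(T^{-C})$ for all $C$. A smooth function is \emph{flat} if it and each of its derivatives are $\lap1$. Implied constants may depend on $K$.

Let $\varphi$ run over an orthonormal Hecke basis of cusp forms and over the Eisenstein series $E(\cdot,\half+it)$, $t>0$, the latter with measure $dt/2\pi$. We write $\int_\varphi$ for the resulting sum and integral. The spectral parameter is $t_\varphi$, the parity is $\epsilon_\varphi$, and the Hecke eigenvalues are extended by $\lambda_\varphi(-n)=\epsilon_\varphi\lambda_\varphi(n)$. Let $F=\operatorname{sym}^2u$. The values $L(\half,\varphi)$ and $L(\half,F\times\varphi)$ are nonnegative \cite{KS} \cite{Lapid}, and vanish for odd $\varphi$.

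By Watson's formula \cite{Watson} and Rankin--Selberg theory, as written out in \cite[\S1]{HK}, and by the lower bound of \cite{HL} at $s=1$, we have with $t=t_\varphi$
\begin{equation}\label{watson}
|\langle u^2,\varphi\rangle|^2\ll\frac{(T+t)^{\varepsilon}\,e^{-\pi\max(0,t-2T)}}{(1+t)(T+t)^{1/2}(1+|t-2T|)^{1/2}}\,L(\half,\varphi)L(\half,F\times\varphi).
\end{equation}

Set
\begin{equation}
U=T^{399/1999},\qquad \tau=1/U .
\end{equation}
Fix $z=\sigma i\in K$ with $\sigma\in SL_2(\mr)$, and let $\kappa_\theta\in SO(2)$ be the rotation by $\theta$. Let $\varphi^\tau(\theta)$ be the value at $r=i\tau$ of the analytic continuation of $r\mapsto\varphi(\sigma\kappa_\theta(e^ri))$. We estimate the two $L$-values in \eqref{watson} separately.

\begin{myprop}\label{first}
For $1\le V\le T^{1/2}$,
\[
\int_{|t_\varphi-2T|\le V}L(\half,F\times\varphi)\lap TV .
\]
\end{myprop}

\begin{myprop}\label{sieve}
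For $T\le T_0\le2T$ and $\bb\in L^2[0,\pi]$,
\[
\int_{|t_\varphi-T_0|\le U}L(\half,\varphi)\Big|\int_0^\pi\bb(\theta)\varphi^\tau(\theta)\,d\theta\Big|^2\lap e^{2\tau T_0}U^2\|\bb\|_2^2 .
\]
\end{myprop}

Both bounds are of Lindel\"of strength on average. Together they give $|u(z)|^4\lap T^{3/2}U^{1/2}$, so the task is to prove Proposition \ref{sieve} for as short a window $U$ as possible.

\section{Preliminary estimates}
We use stationary phase in the following form \cite[Theorems 7.7.5, 7.7.6]{Hormander}. Let $f$ be real, with bounded derivatives and Hessian determinant $\gg1$ in absolute value, on a small ball in $\mr^n$. Let $a$ be supported in the ball, with derivatives of order $j$ of size $\lap Z^j$, and suppose that $Y\ge T^cZ^2$ for a fixed $c>0$. Then, up to a negligible error,
\begin{equation}\label{sp}
\int a(x)e(Yf(x))\,dx=Y^{-n/2}e(Yf(x_*))\sum_{j\ll1}Y^{-j}(\mathcal D_ja)(x_*)\lap Y^{-n/2}.
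\end{equation}
Here $x_*$ is the critical point, if there is one, and $\mathcal D_j$ is a differential operator of order $2j$ depending smoothly on $f$.

In our applications the critical point equations are algebraic, and $a$ is a flat function of algebraic expressions that are $\lap1$ wherever $a$ is not negligible. An algebraic function of bounded degree has $O(1)$ intervals of monotonicity. Hence, as one parameter varies, the sum over $j$ in \eqref{sp} has total variation $\lap1$, and can be removed by partial summation or integration.

We also need Heath-Brown's derivative test \cite[Theorem 1]{HB}. If $j\ge3$ and $|f^{(j)}|\asymp\mu$ on $[0,M]$, then for $M'\le M$,
\begin{equation}\label{hb}
\sum_{m\le M'}e(f(m))\ll M^{1+\varepsilon}\big(\mu+M^{-1}+M^{-2}\mu^{-2/j}\big)^{1/j(j-1)}.
\end{equation}

Next we consider complex distances $\dd=d_1+id_2$ with $|d_2|<\pi/2$. For $0<\vartheta<\pi/2$,
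\begin{equation}\label{hyp}
\Big(\frac{\Re\cosh\dd}{\cos\vartheta}\Big)^2-\Big(\frac{\Im\cosh\dd}{\sin\vartheta}\Big)^2-1=(\sin^2\vartheta-\sin^2d_2)\Big(\frac{\cosh^2d_1}{\cos^2\vartheta}+\frac{\sinh^2d_1}{\sin^2\vartheta}\Big).
\end{equation}
The point-pair invariant with Selberg transform $H$ is \cite[\S1.8]{Iwaniec}
\begin{equation}\label{abel}
\mathcal K(\dd)=-\frac1{\pi\sqrt2}\int_0^\infty\frac{g'(\dd+v)\,dv}{\sqrt{\cosh(\dd+v)-\cosh\dd}},\qquad g(v)=\frac1{2\pi}\int H(t)e^{itv}dt .
\end{equation}
When $H$ has Gaussian decay, $\mathcal K$ is even and holomorphic for $|d_2|<\pi/2$, and \eqref{abel} persists if $d_1>0$ or $d_2\neq0$.

\begin{mylemma}\label{growth}
For $|r|\le1$, the function $\varphi(\sigma\kappa_\theta(e^ri))$ is holomorphic in $r$ and is $\ll(1+t_\varphi)^{O(1)}e^{t_\varphi|\Im r|}$.
\end{mylemma}
\begin{proof}
Take $H(t)=\sum_\pm e^{-(t\pm t_\varphi)^2}$. Then $H(t_\varphi)\varphi$ is the convolution of $\varphi$ with $\mathcal K$, and $\mathcal K(\dd)\ll(1+t_\varphi)^2e^{t_\varphi|d_2|-d_1^2/8}$. The distance from $e^ri$ to a real point satisfies $\cosh\dd=C\cosh(r-r_0)$ with $C\ge1$ and $r_0\in\mr$. So \eqref{hyp} gives $|d_2|\le|\Im r|$, and the usual polynomial bounds for $\varphi$ on $\mh$ finish the proof.
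\end{proof}

\section{An upper bound for the first moment}
Here we prove Proposition \ref{first}. The identity \eqref{recip} below is a case of the reciprocity formula of \cite{HK} and \cite{Kwan}, which follows work of Motohashi \cite{Motohashi} and Li \cite{XLi}. We derive it because the estimate depends on an exact matching of signs.

By positivity we may assume $V\ge T^\varepsilon$. Put
\begin{gather*}
H(t)=\prod_{j=0}^{12}\frac{t^2+(j+\half)^2}{4T^2}\sum_\pm e^{-(t\pm2T)^2/V^2},\\
\widetilde H(w)=\int H(t)\,t\sinh(\pi t)\Gamma(w+it)\Gamma(w-it)\,dt
=\frac{\pi i}{\cos\pi w}\int H(t)\,t\,\frac{\Gamma(w+it)}{\Gamma(1-w+it)}\,dt .
\end{gather*}
Lowering the last contour and using the zeros of $H$ continues $\widetilde H$ holomorphically to $\Re w>-13$; compare \cite[\S3.3]{Motohashi}. For $|\Im w|\ge T$ we have $\widetilde H(w)\ll|w|^{-C}$ for all $C$. This follows from Stirling's formula, directly if $|\Im w|\ge4T$, and otherwise after moving to $\Im t=-V$, which gains a factor $2^{-V}$.

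Let $\omega_\varphi$ be $1/L(1,\operatorname{sym}^2\varphi)$ for cusp forms and $2/|\zeta(1+2it_\varphi)|^2$ for Eisenstein series. Then $\omega_\varphi^{-1}\lap1$ for $t_\varphi\asymp T$. It is enough to bound the value at $s=0$ of the entire function
\[
\mathcal M(s)=\int_\varphi\omega_\varphi\epsilon_\varphi L(\half+s,F\times\varphi)H(t_\varphi).
\]
We omit absolute constant factors. Let $A(m,n)$ be the coefficients of $F$. For $\Re s=2$, the Kuznetsov formula with opposite signs gives
\[
\mathcal M(s)=\sum_{m,c}\frac1{m^{1+2s}c}\int_{(1)}\widetilde H(w-s)\Big(\frac c{2\pi}\Big)^{2w-2s}\sum_n\frac{A(m,n)S(n,-1;c)}{n^{1/2+w}}\,dw .
\]
Move to $\Re w=-1$. The Voronoi formula \cite{MS} states that the left side below is entire, and that for $\Re\nu<0$,
\[
\sum_n\frac{A(m,n)e(n\bar d/c)}{n^\nu}=c\sum_\pm\mathcal G^\pm(1-\nu)\sum_{n_1|mc}\sum_{n_2}\frac{A(n_2,n_1)}{n_1n_2}S\Big(md,\pm n_2;\frac{mc}{n_1}\Big)\Big(\frac{n_2n_1^2}{c^3m}\Big)^{\nu}.
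\]
For the parameters $(2iT,0,-2iT)$ of $F$, the gamma factor is
\begin{equation}\label{G}
\mathcal G^\pm(\xi)=\frac{2\,\Gamma(\xi)\Gamma(\xi+2iT)\Gamma(\xi-2iT)}{(2\pi)^{3\xi}}\Big(\cosh(2\pi T)e^{\mp\pi i\xi/2}+\cos(\pi\xi)e^{\pm\pi i\xi/2}\Big).
\end{equation}
After this substitution, everything except the character sum depends on $m,c$ only through $r=mc$. Opening the Kloosterman sum gives
\[
\sum_{mc=r}\ \sideset{}{^*}\sum_{d\,(c)}e(-d/c)S(md,\pm n_2;r/n_1)=\delta_{n_1=1}\,r\,e(\pm n_2/r).
\]
Therefore $\mathcal M(s)=\sum_{n,r}A(n,1)n^{-1/2}r^{-1/2-2s}f_s(n/r)$, where
\begin{equation}\label{fs}
f_s(y)=\sum_\pm e(\pm y)\int_{(-1)}\widetilde H(w-s)(2\pi)^{2s-2w}\mathcal G^\pm(\half-w)y^w\,dw .
\end{equation}

For $0\le\Re s\le2$, shifting the contour shows that $(y\partial_y)^jf_s(y)=O_T(y^{j-9})$ as $y\to\infty$, and that
\[
f_s(y)=y^{1/2}\big(c_0(s)+c_+(s)y^{2iT}+c_-(s)y^{-2iT}\big)+O_T(y)\qquad(y\to0).
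\]
By Mellin inversion, $\mathcal M(s)$ is the integral of $\widetilde f_s(\nu)L(\half+\nu,F)\zeta(\half+2s-\nu)$ over $\Re\nu=0$. As we continue to $s=0$, the pole of $\zeta$ crosses the contour and contributes $\widetilde f_s(2s-\half)L(2s,F)$. Since $L(0,F)=0$, we obtain
\begin{equation}\label{recip}
\mathcal M(0)=c_0(0)L'(0,F)+\frac1{2\pi}\int\widetilde f_0(iv)L(\half+iv,F)\zeta(\half-iv)\,dv .
\end{equation}
Here $c_0(0)\ll\widetilde H(\half)/T\ll V$, and $L'(0,F)\ll TL(1,F)\lap T$ by the functional equation and \cite{Li}. So the first term is $\lap TV$.

For the second term, put $J(w)=\widetilde H(w)\cosh(2\pi T)\prod_\pm\Gamma(\half-w\pm2iT)$ and $Q=T/V$. Let $-9\le\Re w\le\frac14$ and $\xi=\Im w$. For $|\xi|\le T$, Stirling's formula expresses $J(w)$, up to a negligible error, as the integral over $t>0$ of $H(t)$, times a bounded factor varying on the scale $T$, times
\[
\exp\Big(i\int_{2T}^t\log\frac{t'+\xi}{t'-\xi}\,dt'\Big).
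\]
Thus the phases of the two pairs of gamma factors cancel at $t=2T$. Integration by parts in $t$ gives $\partial_\xi^jJ\ll VQ^{-j}(1+|\xi|/Q)^{-C}$. By Mellin inversion it follows that
\[
J(w)=\int_{1/2}^2W(x)x^{w-1/2}dx+O\big((T+|\xi|)^{-C}\big),\qquad W^{(j)}(x)\ll\frac{VQ^{j+1}}{(1+Q|x-1|)^C},
\]
with $W$ smooth and compactly supported in $(\frac12,2)$.

This error term and the second term of \eqref{G} contribute $O(T^{-C}\min(y^{1/4},y^{j-9}))$ to $(y\partial_y)^jf_0$. The remaining part of $f_0(y)$ is a constant multiple of
\[
y^{1/2}\sum_\pm\int W(x)e(\pm y(1-x))\,dx,
\]
whose logarithmic derivatives are $\ll Vy^{1/2}(1+y/Q)^{-C}$. Hence $\widetilde f_0(iv)\ll(TV)^{1/2}(1+|v|)^{-3}$. By the convexity bound \cite{Li}, the integral in \eqref{recip} is $\lap TV^{1/2}$. This proves Proposition \ref{first}.

\section{The large sieve via a lattice sum}\label{sec:lattice}
We begin the proof of Proposition \ref{sieve}. Define $R$ by $T_0=\pi UR^2$, so that
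\begin{equation}
U\asymp R^{1/2-\eta},\qquad\eta=1/800 .
\end{equation}
The approximate functional equation \cite[Theorem 5.3]{IK} reads
\[
L(\half,\varphi)=\sum_{n\ne0}\frac{\lambda_\varphi(n)}{\sqrt{|n|}}\,\mathcal V(|n|,t_\varphi)
\]
for both parities, apart from polar terms that are negligible below. The weight $\mathcal V(n,t)$ is even and holomorphic in $|\Im t|\le2$, and $n^it^j\partial_n^i\partial_t^j\mathcal V\ll(1+n/T)^{-C}$ for $|t|\asymp T$.

Let $\mathcal K_n$ and $g_n$ correspond in \eqref{abel} to $H_n(t)=\mathcal V(n,t)\sum_\pm e^{-(t\pm T_0)^2/U^2}$. For $n>0$ the pre-trace formula is
\begin{equation}\label{pre}
\int_\varphi H_n(t_\varphi)\frac{\lambda_\varphi(n)}{\sqrt n}\varphi(z_1)\overline{\varphi(z_2)}=\frac1{2n}\sum_{\gamma\in M_2(\mz),\ \det\gamma=n}\mathcal K_n(\operatorname{dist}(z_1,\gamma z_2)),
\end{equation}
up to the negligible contribution of the constant function. For $\lambda_\varphi(-n)$ one replaces $z_2$ by $-\overline{z_2}$ on the right.

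Take $z_1=\sigma\kappa_\theta(e^ri)$ and $z_2=\sigma\kappa_{\theta'}(e^{r'}i)$, and continue to $r=i\tau$, $r'=-i\tau$. Lemma \ref{growth} and \eqref{Kbound} below justify this. The distance becomes the number $\dd$ given by
\begin{equation}\label{cosh}
\cosh\dd=\frac{a^2e^{-2i\tau}+d^2e^{2i\tau}+b^2+c^2}{2n},\qquad
\begin{pmatrix}a&b\\c&d\end{pmatrix}=\kappa_\theta^{-1}\sigma^{-1}\gamma\sigma'\kappa_{\pm\theta'} .
\end{equation}
Here $\sigma'$ is $\sigma$, or its conjugate by $\operatorname{diag}(-1,1)$ in the case of $\lambda_\varphi(-n)$. We use the coordinates
\[
x_1=\tfrac{a+d}2,\quad x_2=\tfrac{a-d}2,\quad x_3=\tfrac{b-c}2,\quad x_4=\tfrac{b+c}2,\qquad\alpha=x_1+ix_3,\quad\beta=x_2+ix_4 .
\]
The two rotations in \eqref{cosh} multiply $\alpha$ and $\beta$ by $e^{i\phi_1}$ and $e^{i\phi_2}$, where $\phi_1,\phi_2$ are the sum and difference of $\theta,\theta'$, up to order and sign. We denote this action by $x\mapsto x^\phi$.

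\begin{mylemma}\label{kernel}
The terms $e^{-2\tau T_0}\mathcal K_n(\dd)$ contribute negligibly outside the region
\begin{equation}\label{tube}
|x_1|\asymp X,\qquad x_2\lap X/U,\qquad x_3\lap X/R,\qquad x_4\lap X/(RU),
\end{equation}
where $X\asymp\sqrt n\lap T^{1/2}$. Inside it they equal $TUR^{-1}(a/d)^{iT_0}$ times a flat function of $x_1/X$, $Ux_2/X$, $Rx_3/X$ and $RUx_4/X$.
\end{mylemma}
\begin{proof}
For $|\Im v|\ll\tau$ we have $g_n'(v)=TU\sum_\pm e^{\pm iT_0v}W_\pm(n,Uv)$, where $W_\pm(n,\xi)$ and its derivatives in $\log n$ and $\xi$ are $\ll(1+n/T)^{-C}(1+|\xi|)^{-C}e^{-2|\xi|/U}$. By \eqref{abel} and evenness,
\begin{equation}\label{Kbound}
\mathcal K_n(\dd)\ll T^3e^{T_0|d_2|-2|d_1|}(1+U|d_1|)^{-C}(1+n/T)^{-C}.
\end{equation}
Put $m=(b^2+c^2)/\cos2\tau$. With $\vartheta=2\tau$, the left side of \eqref{hyp} is
\[
\frac{(2a^2+m)(2d^2+m)}{4n^2}-1\ge\Big(\frac{2ad+m}{2n}\Big)^2-1\ge\frac{(b+c)^2+2\tau^2(b^2+c^2)}n .
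\]
In particular $|d_2|\le2\tau$. By \eqref{Kbound} we may assume that $d_1\lap\tau$ and $2\tau-|d_2|\lap1/T$. The right side of \eqref{hyp} is then $\lap\tau/T\asymp(RU)^{-2}$, which gives the bounds for $x_3$ and $x_4$.

With $\omega=\log(a/d)-2i\tau$, equation \eqref{cosh} says that
\[
\sinh^2\frac\dd2=\Big(1+\frac{bc}n\Big)\sinh^2\frac\omega2+\frac{(b+c)^2}{4n}.
\]
This gives $\omega\lap\tau$, and hence the rest of \eqref{tube}. Since $|\omega|\ge2\tau$, it also shows that $T_0(\dd-\omega)$ is flat, if we choose $d_2<0$. As $|e^{iT_0(\dd-\omega)}|\le1$, the function $e^{iT_0\dd}$ is $e^{2\tau T_0}(a/d)^{iT_0}$ times a flat function.

In \eqref{abel}, the term $W_-$ is negligible. The term $W_+$ gives a constant times
\[
TUe^{iT_0\dd}\int_0^\infty\frac{W_+(n,U\dd+Uv)\,e^{iT_0v}}{\sqrt{\sinh(v/2)\sinh(\dd+v/2)}}\,dv .
\]
Estimating trivially for $v\ll1/T$, and integrating by parts for larger $v$, shows that the integral is $(T\tau)^{-1/2}\asymp R^{-1}$ times a flat function.
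\end{proof}

Let $\Lambda_0=\sigma^{-1}M_2(\mz)\sigma'$, a lattice that varies in a compact set. By positivity, \eqref{pre}, Lemma \ref{kernel} and a smooth dyadic partition, Proposition \ref{sieve} reduces to the following statement. If $1\ll X\lap T^{1/2}$ and $\Phi$ is $(a/d)^{iT_0}$ times a flat function supported on \eqref{tube}, then the integral operator with kernel $S(\theta,\theta')=\sum_{x\in\Lambda_0}\Phi(x^\phi)$ satisfies
\begin{equation}\label{op}
\|S\|_{L^2\to L^2}\lap X^2/R .
\end{equation}
By symmetry we take $x_1>0$. Put $\ell=1+X/U$ if $X\le U^2$, and $\ell=U^{1/2}$ otherwise. In both cases $\ell^2\ll X$ and $X\ell\lap RU$.

\begin{mylemma}\label{schur}
The bound \eqref{op} holds if $\Phi$ is supported on $x_2\lap\ell$.
\end{mylemma}
\begin{proof}
We apply Schur's test. Fix $\theta$, the case of $\theta'$ being the same. Each $x$ contributes for a set of $\theta'$ of measure $\lap1/R$. On \eqref{tube}, both $\alpha\beta$ and $\bar\alpha\beta$ have imaginary part $\lap X/\ell$, and one of them is independent of $\theta'$. So the contributing $x$ lie in $T^\varepsilon$-dilates of $O(\ell^2)$ boxes centered at $0$. These have sides $X\times X\ell^{-2}$ in the $\alpha$-plane and $\ell\times\ell^{-1}$ in the $\beta$-plane, and their directions are spaced by $\ell^{-2}$.

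By Poisson summation applied to a majorant, a box contains $\ll X^2\ell^{-2}N^*$ lattice points, where $N^*$ counts the points of $\Lambda_0^*$ in the polar box. Such a point $(k_\alpha,k_\beta)$ has $k_\alpha\ll1$ and $k_\beta\ll\ell$, and it lies in $\ll\min(\ell^2,\ell/|k_\beta|)$ of the polar boxes. The numbers $N^*$ therefore sum to $O(\ell^2)$, and $\lap X^2$ points $x$ contribute.
\end{proof}

This settles the case $X\le U^2$. For larger $X$, we divide the range $|x_2|\gg U^{1/2}$ dyadically and bound the Hilbert--Schmidt norm of each piece.

\section{A mean square bound for the lattice sum}
The next lemma completes the proof of \eqref{op}, and so of Proposition \ref{sieve}.

\begin{mylemma}\label{ms}
Suppose that $U^2\le X\lap T^{1/2}$ and that $\Phi$ is supported on $|x_2|\asymp\rho X/U\gg U^{1/2}$, where $\rho\lap1$. Then $\iint|S|^2\,d\phi_1d\phi_2\lap X^4/R^2$.
\end{mylemma}

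\begin{proof}
Multiply $\alpha$ by $p=R/X$ and $\beta$ by $q=Up$. This turns $\Lambda_0$ into a lattice $\Lambda$ of covolume $\asymp(pq)^2$. In the new coordinates, $\Phi$ is supported on $x_1\asymp R$, $|x_2|\asymp\rho R$, $x_3,x_4\lap1$. It is a flat function of $x_1/R$, $x_2/\rho R$, $x_3$, $x_4$, multiplied by $e(\psi)$, where
\begin{equation}\label{psi}
\psi(x_1,x_2)=\frac{UR^2}2\log\frac{x_1+x_2/U}{x_1-x_2/U}=R^2\frac{x_2}{x_1}+\frac{R^2x_2^3}{3U^2x_1^3}+\cdots .
\end{equation}
With $P=1+p$, we have
\begin{equation}\label{ranges}
P\ll R^{2\eta},\qquad P/p\lap U^{1/2},\qquad q\ll\rho R,\qquad U\lap\rho R .
\end{equation}

\emph{Differencing.} Put
\[
Y_1=R^{5/16},\qquad Y_2=R^{11/16+2\eta},\qquad Y_2'=\min(Y_2,\rho R),
\]
so that $Y_1Y_2\asymp R^2/U^2$. Write $S$ as an integral of sums in which $(x_1,x_2)$ is smoothly restricted to a $Y_1\times Y_2'$ rectangle. Cauchy's inequality and Poisson summation give
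\[
\iint|S|^2\ll\frac{\rho R^4}{Y_1Y_2'(pq)^2}\,|\Sigma|,\qquad\Sigma=\sum_{h\in\Lambda}\sum_{k\in\Lambda^*}I(h,k),
\]
where, for a fixed smooth $\chi$ of compact support,
\[
I(h,k)=R^{-2}\iint\chi\Big(\frac{h_1}{Y_1},\frac{h_2}{Y_2'}\Big)\int_{\mr^4}\Phi(x+h^\phi)\overline{\Phi(x)}e(-k^\phi\cdot x)\,dx\,d\phi .
\]
Here $h_j$ and $k_j$ are the coordinates of $h^\phi$ and $k^\phi$, so they depend on $\phi$. Since $\rho Y_2/Y_2'=\max(\rho,Y_2/R)\lap\rho^{1/2}$, it suffices to prove
\begin{equation}\label{goal}
\Sigma\lap\rho^{-1/2}.
\end{equation}

For $h=0$ we undo the Poisson summation. There are $\ll\rho^2R^4/(pq)^2$ relevant points $x$, each contributing for a set of $\phi$ of measure $\lap1/(\rho R^2)$. These terms therefore give $\lap\rho$.

For $h=(h_\alpha,h_\beta)\ne0$, put
\[
A=|h_\beta|\ll Y_2',\quad B=|h_\alpha|\ll Y_1,\quad D=\max(B,A/U)\gg p,\quad E=\max(A,\rho B),
\]
and $A_1=1+A$, $B_1=1+B$. Note that $\rho D\le E$, so $RE$ exceeds a power of $T$. After integration over $x_3,x_4$, the integral $I$ is over $x_1,x_2,\phi_1,\phi_2$, with phase
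\begin{equation}\label{phase}
\psi(x_1+h_1,x_2+h_2)-\psi(x_1,x_2)-k_1x_1-k_2x_2 .
\end{equation}
Its amplitude is flat in $x_1/R$, $x_2/\rho R$, $h_1/Y_1$, $h_2/Y_2'$, $h_3,h_4,k_3,k_4$, and is negligible unless
\begin{equation}\label{align}
h_3,\ h_4,\ k_3,\ k_4\lap1 .
\end{equation}
Integration by parts in $(x_1,\phi_1)$ allows us to assume that $|k_\alpha|\ll E$. Integration by parts in $x_1$ and $x_2$ allows us to assume that, for some $\phi$ satisfying \eqref{align} and some $\lambda\asymp1$, namely a value of $R^2/x_1(x_1+h_1)$,
\begin{equation}\label{grad}
k_1+\lambda h_2\lap1+\rho B,\qquad k_2+\lambda h_1\lap\rho A/U^2+1/U .
\end{equation}
An angular derivative of the amplitude then costs $\lap1+A+B$, and the square of this is smaller than $RE$ by a power of $T$, as \eqref{sp} requires.

\emph{Counting.} We divide $A_1$ and $B_1$ dyadically. The lattice $\Lambda$ has $O(1)$ points in a product of discs of radii $p$ and $q$. So a dyadic class contains
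\begin{equation}\label{counth}
\ll(1+B_1/p)^2(1+A_1/q)^2
\end{equation}
vectors $h$. Likewise $\Lambda^*$ has $O(1)$ points in a product of discs of radii $1/p$ and $1/q$. For given $h$, \eqref{align} and \eqref{grad} confine $k_\alpha$ to a rectangle with sides $\lap1+E$ and $1+E/B_1$, and $k_\beta$ to one with sides $\lap B_1$ and $1+B/A_1$. The number of $k$ is thus
\begin{equation}\label{K1}
\lap q^2B_1(1+B/A_1)(P+pE)(P+pE/B_1).
\end{equation}
If $A>U$ we can do better. Then $|k_\alpha|\asymp A$. Knowing $k_\alpha$ to within $1/p$ determines $\phi_1$ modulo $\pi$ to within $\lap P/pA$, and $\lambda$ to within $\lap(\rho B+P/p)/A$. Also $\phi_2$ is determined modulo $\pi$ to within $\lap1/A$. The second relation in \eqref{grad} now shows that the number of $k$ is
\begin{equation}\label{K2}
\lap pA\Big(P+\frac{pA}{B_1}\Big)\,q\Big(P+\frac{q\rho D^2}A+\frac{qPB}{pA}\Big).
\end{equation}

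\emph{The integrals.} Let $L=R^{\eta/7}$, and suppose for now that $|B-A/U|>L$. Put $\Delta=|B-A/U|/D$. We claim that
\begin{equation}\label{I}
I\lap\begin{cases}R^{-2}(DE)^{-1}\Delta^{-1/2},&\text{if }A\ge C\rho B\text{ or }A\le\rho B/C,\\ R^{-3/2}B^{-2}E^{-1/2},&\text{otherwise,}\end{cases}
\end{equation}
where $C$ is a large constant.

Substitute $x_1=Ry$ and $x_2=R(E/D)w$, so that $R^{-2}dx_1dx_2=(E/D)\,dy\,dw$ and $|w|\asymp\rho D/E\le1$. The phase \eqref{phase} becomes $REf$. Up to $o(1)$ in each derivative,
\begin{equation}\label{f}
f=\frac{ay-bw}{y^2-\epsilon^2w^2}-cy-dw,\qquad(a,b,c,d)=\Big(\frac{h_2}E,\frac{h_1}D,\frac{k_1}E,\frac{k_2}D\Big),\quad\epsilon=\frac E{UD}\le1 .
\end{equation}
Here $b,c$ are bounded sinusoids in $\phi_1$, while $a,d$ are bounded sinusoids in $\phi_2$, and $\epsilon w=o(1)$. We need three facts about the Hessian.
\begin{enumerate}
\item In the variables $x_1\pm x_2/U$ the function \eqref{psi} separates. Hence the Hessian of $f$ in $(y,w)$ has determinant of size $\asymp|h_1^2-h_2^2/U^2|/D^2$. By \eqref{align} this is $\asymp\Delta$.
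\item Where $f_{\phi_1}=f_{\phi_2}=0$, we have $k_3\ll\rho|h_3|$ and $h_4\ll\rho|k_4|$. All mixed second derivatives of $f$ involving an angle are then $\lap1/D$.
\item At a critical point, up to $o(1)$,
\[
f_{\phi_1\phi_1}=-\frac ay+\frac{3bw}{y^2},\qquad f_{\phi_2\phi_2}=-\frac ay-\frac{bw}{y^2},\qquad|a|=\frac AE,\qquad|bw|\asymp\frac{\rho B}E .
\]
\end{enumerate}
Split the domain into small pieces, and discard those on which the gradient of $f$ is $\gg1$.

If $A\le\rho B/C$, then $\Delta\asymp1$, the full Hessian is nondegenerate, and \eqref{sp} gives \eqref{I}.

If $A\asymp\rho B$, then $\Delta\asymp1$ and at least one of the two derivatives in (3) is $\gg1$ in size. We apply \eqref{sp} in $y$, $w$ and that angle. Since $|h_\alpha|=B$ and $|k_\beta|\asymp B$, the other angle is confined by \eqref{align} to a set of measure $\lap1/B$. This gives \eqref{I}.

If $A\ge C\rho B$, the Hessian in $(y,\phi_1,\phi_2)$ is close to $a\operatorname{diag}(2/y^3,-1/y,-1/y)$ with $|a|=1+o(1)$. We apply \eqref{sp} in these variables. The second derivative of the critical value in $w$ is the quotient of the $4\times4$ and $3\times3$ determinants. By (1) and (2) it has size $\asymp\Delta$, because $\Delta\ge L/D$. The second derivative test for integrals proves \eqref{I}.

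We now prove \eqref{goal} in five cases.

\emph{Case 1: $|B-A/U|\le L$ and $A\le L^2$.} Here $p\ll B\ll L$. For fixed $\phi$, repeat the argument above in the variables $y,w$ alone, defining $D,E$ with $|h_2|,|h_1|$ in place of $A,B$. If this makes $RE\lap1$, use the trivial bound instead. The normalized integral over $x_1,x_2$ is then
\[
\lap\min\big(1,R^{-1}|h_1^2-h_2^2/U^2|^{-1/2}\big).
\]
Since $A/U=o(B)$, integration over $\phi_1$ gives $I\lap1/(RB)$. There are $\ll B^2/p^2$ vectors $h$ with $|h_\alpha|\asymp B$, and $\lap q^2L^{12}$ vectors $k$ for each. The total is $\lap U^2L^{13}/R\ll1$.

\emph{Case 2: $|B-A/U|\le L$ and $A>L^2$.} For fixed $x_2$ and suitable origins for the angles, the phase is $RA(\pm y^{-1}\cos\phi_2-c'y\cos\phi_1+o(1))$, with $c'=|k_\alpha|/A\asymp1$. So \eqref{sp} gives $I\lap(RA)^{-3/2}$. If $A\le U$, then
\begin{equation}\label{small}
(1+A/q)(P+pA)\ll PA,
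\end{equation}
and \eqref{counth}, \eqref{K1} give a total $\lap P^4L^3U^{5/2}R^{-3/2}\ll1$. If $A>U$, then $h_\alpha$ lies in an annulus of width $O(L)$ determined by $h_\beta$, so there are $\ll P^4L^2A^3/U(pq)^2$ vectors $h$. By \eqref{K2} the total is
\[
\lap(PL)^5A^{5/2}R^{-3/2}\big(q^{-1}+AU^{-2}\big)\lap R^{-1/32+17\eta}\ll1 .
\]

In the remaining cases $|B-A/U|>L$, so \eqref{I} is available.

\emph{Case 3: $A\le U$.} Now $D=B>L$ and $\Delta\asymp1$. Suppose first that $A\lap B$. Then $A\le q^2$ and $A^2\le Uq$, whence $(1+A/q)^2(P+pE)\lap P(1+E)$. By \eqref{counth} and \eqref{K1} there are $\lap P^4U^2B^4(1+E)/A_1$ pairs $(h,k)$. The two alternatives in \eqref{I} give respectively
\[
P^4U^2R^{-2}\big(B^3+B^2/\rho\big)\qquad\text{and}\qquad P^4U^2R^{-3/2}B^{3/2}\rho^{-1/2}.
\]
By \eqref{ranges} both are $\lap R^{-1/32+6\eta}\rho^{-1/2}$. Otherwise $A$ is larger than $B$ and $C\rho B$, and $I\lap1/(R^2AB)$. Then \eqref{counth}, \eqref{K1} and \eqref{small} give a total
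\[
\lap P^4U^2R^{-2}B(BU^{1/2}+U)\ll R^{-1/8+6\eta}.
\]

\emph{Case 4: $A>U$, and either $AB<R$ or $\rho<R^{-4\eta}$.} Here $E=A$. The bound \eqref{counth} is $\ll P^4(AB_1/pq)^2$. By \eqref{K2}, \eqref{I} and \eqref{ranges}, the total is
\begin{equation}\label{case4}
\lap P^4\Delta^{-1/2}\cdot\frac{A^2}{R^2}\big(DU^{1/2}+A\big)\Big(U^{-1/2}+\frac{\rho D^2}A+\frac{DU^{1/2}}A\Big).
\end{equation}
If $\Delta\le\frac12$, then $D\asymp A/U\ll R^{3/16+3\eta}$ and $\Delta^{-1}\le D$. The expression after the dot is then $\lap R^{-3/16+7\eta}$, so \eqref{case4} is $O(1)$.

If $\Delta>\frac12$, that expression is $\lap R^{-1/16+4\eta}+\rho(AD/R)^2$, which suffices when $AB\le R^{15/16}$. When $AB>R^{15/16}$ we have $D=B\gg p$ and $A\gg q$, so the factor $P^4$ can be dropped. As $AB\ll R^{1+2\eta}$, the hypothesis of this case gives $\rho(AB/R)^2\lap1$.

\emph{Case 5: $AB\ge R$ and $\rho\ge R^{-4\eta}$.} Now
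\[
R^{11/16}\ll A\ll R^{11/16+2\eta},\qquad R^{5/16-2\eta}\ll B\ll R^{5/16}.
\]
Absolute values would give $R^{4\eta}$, so we need cancellation in the sum over $k$.

Fix $h$. By \eqref{align}, $\phi$ is close to one of four points at which $h_3=h_4=0$. We treat these separately, and take the point in question as the origin of the angles. Put $\mathbf k=(k_\alpha/A,k_\beta/B)$. By \eqref{align} and \eqref{grad}, $\mathbf k$ lies in a box $\mathcal B$ about a segment $\{\lambda\mathbf e:\lambda\asymp1\}$, where $\mathbf e=(\pm1,\pm1)\in\mathbb C^2$. The box has width $\lap B/A$ in the other real direction and $\lap1/B$ in the two imaginary directions. The proof of \eqref{K2} shows that $\mathcal B$, or any $T^\varepsilon$-dilate of it, contains $\lap(pq)^2AB$ of the points $\mathbf k$.

In \eqref{f} we now have $\epsilon=o(1)$. For $\mathbf k$ near $\lambda\mathbf e$, there is a nondegenerate critical point near $(y,w,\phi_1,\phi_2)=(\lambda^{-1/2},0,0,0)$. Its critical value $G(\mathbf k)$ has bounded derivatives, and $G(\lambda\mathbf e)=\pm2\sqrt\lambda$ up to $o(1)$ in each derivative. By \eqref{sp},
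\begin{equation}\label{asym}
I(h,k)=\frac{W(\mathbf k)}{R^2AB}\,e(RA\,G(\mathbf k))
\end{equation}
up to a negligible error, where $W\lap1$ has total variation $\lap1$ on every line.

Next we find a lattice direction nearly parallel to $\mathbf e$. Let $s=\lceil pU^{1/2}\rceil$, $\delta_1=s/qB$ and $\delta_2=s/pA$. Then $\delta_1\le\delta_2$, and up to factors $T^\varepsilon$ they equal $1/(U^{1/2}B)$ and $U^{1/2}/A$. The vectors $s\mathbf k$ form a lattice of covolume $\asymp\delta_1^2\delta_2^2$, whose nonzero elements have length $\gg\delta_1$. Apply Minkowski's theorem to a cylinder with axis $\mathbf e$, radius $c_1\delta_1$ and length $\asymp c_1^{-3}\delta_2^2/\delta_1$, where $c_1$ is a small constant. This gives a nonzero vector $\mathbf v$ at angle $O(c_1)$ from $\mathbf e$, with
\[
|\mathbf v|=R^{-\xi},\qquad 5/16\le\xi\le9/16 .
\]

Put $M=R^{3/16-7\eta}$. Then $M|\mathbf v|=o(1)$ and $M\delta_1\ll B/A\ll1/B$. So we may replace $\mathbf k$ by $\mathbf k+m\mathbf v$ and average over $m\le M$, with $\mathbf k$ still confined to a box of the same shape as $\mathcal B$. If $c_1$ is small enough, the $j$-th derivative of $RA\,G(\mathbf k+m\mathbf v)$ in $m$ has size $\asymp RA|\mathbf v|^j=R^{-\nu}$, say, for $j\le6$. We choose $j$ as follows.
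\[
\begin{array}{c|c|c}
\xi&j&\nu\\ \hline
{[0.3125,\,0.36]}&6&[0.18,\,0.48]\\
{[0.36,\,0.44]}&5&[0.105,\,0.52]\\
{[0.44,\,0.5625]}&4&[0.065,\,0.57]
\end{array}
\]
Since $M=R^{0.17875}$, in each row
\[
\min\big(\nu,\ 0.17875,\ 0.3575-2\nu/j\big)\ge j(j-1)/200 .
\]
Thus \eqref{hb} and partial summation save a factor $R^{1/200}=R^{4\eta}$ in the sum over $m$. There are $\ll(AB/pq)^2$ vectors $h$. By \eqref{asym} the total in this case is $\lap(AB/R)^2R^{-4\eta}\ll1$. This proves \eqref{goal}.
\end{proof}

\section{Completion of the proof}
The mean of $u$ over the circle of radius $r$ about $z$ is $P_{-1/2+iT}(\cosh r)u(z)$. We continue this identity to $r=i\tau$. By Mehler's formula,
\[
P_{-1/2+iT}(\cos\tau)=\frac2\pi\int_0^\tau\frac{\cosh(Tv)\,dv}{\sqrt{2\cos v-2\cos\tau}}\asymp\frac{e^{\tau T}}{(\tau T)^{1/2}} .
\]
H\"older's inequality therefore gives
\begin{equation}\label{holder}
|u(z)|^4\ll(T/U)^2e^{-4\tau T}\int_0^\pi|u^\tau(\theta)|^4\,d\theta .
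\end{equation}

By \eqref{watson} and Lemma \ref{growth}, the spectral expansion of $u^2$ also continues, giving
\[
u^\tau(\theta)^2=\frac3\pi+\int_\varphi\langle u^2,\varphi\rangle\,\varphi^\tau(\theta).
\]
The same two bounds show that all terms outside $2T-T^\varepsilon U\le t_\varphi\le2T+T^\varepsilon$ contribute a negligible multiple of $e^{2\tau T}$. Cover this range by $\lap1$ windows $|t_\varphi-T_0|\le U$ with $T_0\le2T$. Integrate against a function $\bb$ with $\|\bb\|_2=1$, and apply \eqref{watson}, Cauchy's inequality and Proposition \ref{sieve}. On taking the supremum over $\bb$, we obtain
\[
\int_0^\pi|u^\tau(\theta)|^4\,d\theta\lap e^{4\tau T}U^2\,T^{-3/2}\Big(1+\int_{|t_\varphi-2T|\le T^\varepsilon U}\frac{L(\half,F\times\varphi)}{(1+|t_\varphi-2T|)^{1/2}}\Big).
\]
By Proposition \ref{first} and a dyadic division, the last factor is $\lap TU^{1/2}$. Inserting this into \eqref{holder} gives
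\begin{equation}
|u(z)|\ll T^{3/8+\varepsilon}U^{1/8}=T^{\frac25-\frac1{19990}+\varepsilon},
\end{equation}
which proves Theorem \ref{thm}.

\medskip
\noindent{\bf Remark.} Suppose that $L(\half,\varphi)\ll(1+t_\varphi)^\varepsilon$ for all $\varphi$. Then Proposition \ref{sieve} needs only the term $n=1$ of \eqref{pre}, without the factor $\mathcal V$, and Section \ref{sec:lattice} proves it with $U=T^\varepsilon$. The argument above then gives $u(z)\ll T^{3/8+\varepsilon}$, with no hypothesis on $L$-functions of higher degree.

\begin{thebibliography}{99}
\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).
\bibitem{Blomer} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu 19 (2020).
\bibitem{BKY} V. Blomer, R. Khan and M. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. 162 (2013).
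\bibitem{HB} D. R. Heath-Brown, \emph{A new $k$-th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. 296 (2017).
\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1990.
\bibitem{HH} J. Hou and X. Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.
\bibitem{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.
\bibitem{Iwaniec} H. Iwaniec, \emph{Spectral Methods of Automorphic Forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
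\bibitem{KS} S. Katok and P. Sarnak, \emph{Heegner points, cycles and Maass forms}, Israel J. Math. 84 (1993).
\bibitem{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi 12 (2024).
\bibitem{Kwan} C.-H. Kwan, \emph{Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions I: the cuspidal case}, Algebra Number Theory 18 (2024).
\bibitem{Lapid} E. Lapid, \emph{On the nonnegativity of Rankin--Selberg $L$-functions at the center of symmetry}, Int. Math. Res. Not. (2003).
\bibitem{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem{XLi} Xiaoqing Li, \emph{Bounds for $GL(3)\times GL(2)$ $L$-functions and $GL(3)$ $L$-functions}, Ann. of Math. 173 (2011).
\bibitem{MS} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $GL(3)$}, Ann. of Math. 164 (2006).
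\bibitem{Motohashi} Y. Motohashi, \emph{Spectral Theory of the Riemann Zeta-Function}, Cambridge Univ. Press, 1997.
\bibitem{Sarnak} P. Sarnak, \emph{Integrals of products of eigenfunctions}, Int. Math. Res. Not. (1994).
\bibitem{Watson} T. Watson, \emph{Rankin triple products and quantum chaos}, thesis, Princeton University, 2002.
\bibitem{Young} M. Young, \emph{A note on the sup norm of Eisenstein series}, arXiv:1504.03272.
\end{thebibliography}
\end{document}
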